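\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\add}{add}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
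\newtheorem{definition}[theorem]{Definition}

\title[Undecidability of the existence of stability conditions]{Existence of stability conditions on smooth and proper categories is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that no algorithm decides whether a smooth and proper dg category carries a numerical Bridgeland stability condition. The examples come from a single order on a projective fourfold, whose derived category is cut into two pieces and reglued by a twist. A stability condition on such a category cuts into local data, which must match along curves of conifold points. Flops of length three turn the matching conditions into the steps of a universal counter machine, and a stability condition exists exactly when the machine halts.
\end{abstract}
\maketitle

\section{Introduction}

The first question about the space of stability conditions \cite{Bri} on a triangulated category is whether it is empty. For derived categories of smooth projective varieties, C.~Li \cite{Li} recently proved that it never is, and Z.~Li \cite{ZLi} treated twisted varieties. For general smooth and proper dg categories there are obstructions. Phantom categories have no stability conditions, and there are also examples with Grothendieck group of positive rank \cite{HW}. One would therefore like a criterion for existence.

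Fukaya categories of surfaces suggest what it could look like. Haiden, Katzarkov and Kontsevich \cite{HKK} construct stability conditions on them from flat structures. Takeda \cite{Tak} proves that there are no others when the surface is fully stopped, which is the smooth and proper case. His method cuts a stability condition into local pieces and identifies the collections of pieces that glue. This reduces a global problem to a few calculations, and he proposes to extend the method beyond surfaces.

The purpose of this paper is to show that, for smooth and proper categories in general, no such method can lead to an effective criterion.

\begin{theorem}\label{thm:main}
There are a complex projective fourfold $Y$, an order $\Lambda$ on $Y$, and a computable sequence of smooth and proper dg categories $\cD_n$, each glued from the derived categories of $\Lambda$ on two Zariski open subsets, with the following properties.
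\begin{enumerate}
\item If the $n$th Turing machine halts, then $\cD_n$ has a numerical stability condition with the support property.
\item If it does not halt, then $\cD_n$ has no numerical stability condition, even if the support property and local finiteness are not required.
\end{enumerate}
In particular, the existence of a numerical stability condition on a smooth and proper dg category is undecidable.
\end{theorem}

Here `computable' means that $(Y,\Lambda)$ is defined over a fixed finitely generated field, and that an algorithm produces from $n$ the two open sets and the complex of coherent bimodules used for gluing.

The local pieces in these examples are completely understood, so all the difficulty lies in gluing them. The fourfold contains curves of conifold points, which we call \emph{wires}. They meet at finitely many \emph{junctions}, where $\Lambda$ describes a deformation of a flop of length three. We show that a stability condition determines a silting object at every junction, and that these objects agree along the wires (Theorem \ref{thm:cut}). A silting object on a wire has winding numbers indexed by a coset of $\ZZ$ in $\QQ$, and only finitely many are nonzero. A junction identifies the winding number with index $x$ on one wire with those with indices $2x$ and $3x$ on other wires. These multiplications suffice to run a counter machine. The regluing creates one nonzero winding number, which then propagates for as long as the machine runs.

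Several ideas are borrowed. The encoding of machines by multiplications on residue classes is Conway's \cite{Con}, and the reversible machines we need are Morita's \cite{Mor}. The regluing is in the spirit of Hironaka's nonprojective threefold. The local theory is due to Van den Bergh, Donovan--Wemyss and Shimpi \cite{VdB,DW1,DW2,Shi}. Winding numbers are an algebraic version of winding around the punctures of the stringy K\"ahler moduli space of \cite{HiW,DW2}. The use of $\Pic^0$ to localize stability conditions comes from Polishchuk and Fu--Li--Zhao \cite{Pol,FLZ}.

Section \ref{sec:background} sets up the local models, and Section \ref{sec:lemmas} contains general facts about stability conditions. Winding numbers are defined in Section \ref{sec:winding}. The global categories are built and cut in Section \ref{sec:cut}, and the machine appears in Section \ref{sec:machine}.

\section{Background}\label{sec:background}

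\subsection{Conventions}
We work over $\CC$. Triangulated categories come with dg enhancements, functors between them are derived, and $D^b(Y,\Lambda)$ is the bounded derived category of coherent $\Lambda$-modules.

A stability condition is a pair $\sigma=(Z,\cP)$ of a central charge and a compatible slicing. It is \emph{numerical} if $Z$ vanishes on the kernel of the Euler form. It has the \emph{support property} if $Z$ factors through a finite rank quotient of $K_0$ on which $\|E\|/|Z(E)|$ is bounded for semistable $E$. We write $\phi^\pm(E)$ for the extreme Harder--Narasimhan (HN) phases of $E$.

A \emph{silting object} is a generator $T$ with $\Hom(T,T[i])=0$ for $i>0$, considered up to multiplicities of summands. If $T=V\oplus V'$ with $V,V'$ indecomposable, the \emph{left mutation keeping $V$} replaces $V'$ by the cone of its minimal left $\add V$-approximation. Right mutation is the inverse operation \cite{AI}.

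\subsection{Flops}
Let $X_0\to\Spec R_0$ be a flopping contraction of an irreducible curve in a smooth threefold, with $R_0$ complete local. Then $R_0$ is a hypersurface. We need two cases: the conifold $x_1x_2=x_3x_4$, and a flop of length three. Degrees of bundles are measured on the reduced exceptional curve. We use the following results.
\begin{enumerate}
\item[(F1)] There are indecomposable bundles $\cV_k$, $k\in\ZZ$, such that $T_k=\cV_k\oplus\cV_{k+1}$ is tilting and is the left mutation of $T_{k-1}$ keeping $\cV_k$. The numbers $\deg\cV_k/\rk\cV_k$ run in increasing order through $\ZZ$ for the conifold, and through $\frac12\ZZ\cup\frac13\ZZ$ in length three \cite{VdB,DW2}.
\item[(F2)] Let $I_k\subset\End(T_k)$ be the ideal of maps factoring through $\add\cV_k$, and let $B_k$ be the quotient. Then $I_k$ is a derived invertible bimodule, and there is a projective resolution
\[0\to P_{k+1}\to P_k^{\oplus m}\to P_k^{\oplus m}\to P_{k+1}\to B_k\to0,\]
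where $P_i$ corresponds to $\cV_i$ \cite{DW1,DW2}.
\item[(F3)] Every tilting complex on $X_0$ is a shift of an iterated mutation of $T_0$ \cite[Corollary 3.2]{Shi}.
\item[(F4)] A flop of length three has a one-parameter deformation in whose nearby fibres the exceptional locus consists of disjoint $(-1,-1)$-curves. Each has class $j$ times that of the original curve, with $j\in\{1,2,3\}$, and all three values occur \cite[\S2]{BKL}.
\end{enumerate}

\subsection{The local models}
The \emph{wire model} $X\to\Spec R$ is the product of the resolved conifold with a smooth curve germ with coordinate $s$. The \emph{junction model} is one fixed deformation as in (F4), with parameter $s$. We take it algebraic, pulled back from the partial simultaneous resolution of the $E_6$ singularity. After a base change in $s$, the singular locus of $\Spec R$ is a union of sections. We call these \emph{branches}, and call $j$ the \emph{multiplicity} of a branch. We use henselian or complete germs as convenient, and silting objects are always taken over completions.

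An \emph{orientation} of an ordinary double point is a choice of one of its two small resolutions, or equivalently of a ruling of its tangent cone. The resolution $X$ orients each branch.

Tilting bundles and their exchange sequences lift from $X_0$ to $X$, so (F1) holds on $X$. So does (F2). Indeed, the resolution shows that $B_k$ has no self-extensions in degrees $1$ and $2$, so it lifts to a module that is flat over the curve. By Nakayama's lemma this lift is the quotient $\End(T_k)/I_k$ formed on $X$. The resolution and the invertibility of $I_k$ then lift as well.

Fix $\zeta\in\QQ$ with denominator divisible by $5$. For sufficiently divisible $N$ there is a unique bundle $\cM=\cV_l^{\oplus a}\oplus\cV_{l+1}^{\oplus b}$ with $a,b>0$, rank $N$ and degree $-N\zeta$. The order $\Lambda=\End(\cM)$ depends only on $N$ and on $\zeta$ modulo $\ZZ$. We call it the model of \emph{type} $\zeta$, and identify $D^b(X)$ with $D^b(\Lambda)$. Define the \emph{slope} of an object of nonzero rank by
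\[\lambda(F)=\deg F/\rk F+\zeta,\]
so that $\Lambda$ has slope zero. The slopes of the $\cV_k$ are called \emph{critical}. They form the set
\[\zeta+\ZZ\quad\text{for a wire},\qquad \zeta+(\tfrac12\ZZ\cup\tfrac13\ZZ)\quad\text{for a junction}.\]
Passing to the generic point of a branch of multiplicity $j$ preserves ranks and multiplies degrees by $j$. A tilting bundle on the resolved conifold is a sum of copies of two consecutive line bundles. Hence a junction of type $\zeta$ restricts there to a wire of type $j\zeta$, and all slopes are multiplied by $j$.

\subsection{Twists}
For a critical slope $\lambda=\lambda(\cV_k)$, let $\tau_\lambda$ be the autoequivalence given by $I_k$. By (F2), it acts trivially on $K_0$, fixes $\cV_k$, and takes $T_k$ to its double left mutation keeping $\cV_k$.

\begin{lemma}\label{lem:twist}
The functor $\tau_\lambda$ is given by a complex of bimodules $[\Lambda\to\Lambda_\lambda]$. Here $\Lambda\to\Lambda_\lambda$ is a module-finite ring epimorphism, whose modules are the $\Lambda$-modules $M$ with $\RHom(\cV_k,M)=0$. On a wire it depends only on $\Lambda$, the orientation and $\lambda$. On a branch of multiplicity $j$ of a junction, $\tau_\lambda$ restricts to $\tau_{j\lambda}$ if $j\lambda$ is critical there, and to the identity otherwise.
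\end{lemma}
\begin{proof}
The bundles $T_l$ and $T_k$ are comparable in the silting order, and the fibres of $X$ have dimension at most one. Thus $\cM$ is a two-term complex over $\add T_k$. By rigidity its two terms have no common summand, so $\cV_{k+1}$ occurs in just one degree, say $b$ times. Conjugating $\End(T_k)\to B_k$ by the derived equivalence therefore gives a ring map $\Lambda\to\mathrm{Mat}_b(B_k)$. Restriction of modules along it is fully faithful, with the stated image.

A ring epimorphism is determined, up to unique isomorphism, by its category of modules. A rigid two-term complex is determined by its class in $K_0$. This proves the assertion about wires. On a branch, $T_k$ becomes a sum of copies of two consecutive line bundles. If $j\lambda$ is critical, then $\cV_k$ is a sum of copies of the one with that slope. Otherwise it contains both, so it generates and $\Lambda_\lambda$ vanishes along the branch.
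\end{proof}

\section{Lemmas about stability conditions}\label{sec:lemmas}

\subsection{Families over a curve}

\begin{lemma}\label{lem:constant}
Let $\cH$ be the heart of a bounded t-structure on $\cD$, and let $r\ge0$ be an additive function on $\cH$. Let $C$ be a smooth connected projective curve and $\Phi:D^b(C)\to\cD$ an exact functor. For each $i$, the limit
\[b^i(c)=\lim_{m\to\infty}\frac1m\, r\bigl(H^i\Phi(\cO_{mc})\bigr)\]
exists and is independent of the point $c\in C$.
\end{lemma}
\begin{proof}
The function $r\circ H^i$ is subadditive on triangles, so the limit exists. Extend $b^i$ additively to effective divisors $\Delta$. The triangle $\cO\to\cO(m\Delta)\to\cO_{m\Delta}$ shows that $b^i(\Delta)=\lim r(H^i\Phi(\cO(m\Delta)))/m$. This depends only on the linear equivalence class of $\Delta$. If $C$ has genus $g$, then $(m+g)c$ is equivalent to $mc'$ plus an effective divisor. Hence $(m+g)b^i(c)\ge m\,b^i(c')$ for all $m$. Let $m\to\infty$, and then exchange $c$ and $c'$.
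\end{proof}

The next lemma is a version of results in \cite{Pol,FLZ} that needs no finiteness assumption on $\sigma$.

\begin{lemma}\label{lem:local}
Let $\cA$ be a quasi-coherent dg algebra with bounded coherent cohomology on a projective variety $Y$. Let $\alpha:Y\to A$ be a morphism to an abelian variety, and let $y$ be an isolated point of a fibre of $\alpha$. For any stability condition on $\Perf(Y,\cA)$, the HN factors of an object supported at $y$ are supported at $y$.
\end{lemma}
\begin{proof}
We first show that tensoring by $\alpha^*L$, for $L\in\Pic^0(A)$, preserves each $\cP(\phi)$. Join $L$ to $\cO_A$ by a family $L_c$ over a smooth projective curve $C$. For $E\in\cP(\phi)$, let $\Phi$ be the functor with kernel the family $E\otimes\alpha^*L_c$. Take $\psi\in(\phi-1,\phi)$, and put
\[\cH=\cP(\psi,\psi+1],\qquad r=\Im(e^{-i\pi\psi}Z).\]
The object $\Phi(\cO_{mc})$ is the tensor product of $E\otimes\alpha^*L_c$ with a unipotent bundle of rank $m$. Tensoring by such a bundle is t-exact and multiplies classes by $m$. Therefore $b^i(c)=r(H^i(E\otimes\alpha^*L_c))$. By Lemma \ref{lem:constant}, $r(H^i(E\otimes\alpha^*L))=0$ for $i\ne0$. For all but finitely many $\psi$ this says that $E\otimes\alpha^*L\in\cH$. Hence $E\otimes\alpha^*L\in\cP(\phi)$.

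An object supported at $y$ is invariant under these tensor products, and so is each term $F$ of its HN filtration. A complex on $A$ that is invariant under $\Pic^0(A)$ has finite support \cite{FLZ}. Applying this to $\alpha_*F(m)$ for $m\gg0$, we see that $F$ is supported on finitely many fibres. The filtration therefore splits into a part at $y$ and a part away from $y$. The second part is an HN filtration of zero, so it vanishes.
\end{proof}

\subsection{Existence for orders}
The next statement extends the existence results of \cite{Li,ZLi} to the orders we use. We claim no novelty for it, and include a proof for completeness.

\begin{proposition}\label{prop:exist}
Let $\Lambda$ be a coherent algebra of finite global dimension on a projective variety $Y$. Then $\cD=D^b(Y,\Lambda)$ has a numerical stability condition with the support property.
\end{proposition}
\begin{proof}
Choose a finite map $Y\to\PP^d$. Let $U:\cD\to D^b(\PP^d)$ be the pushforward and $F$ its left adjoint. The functor $U$ is conservative, and $UF$ is the tensor product with a coherent sheaf. Resolve this sheaf by finitely many sums of line bundles.

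Li's stability conditions $\sigma_{a,0}$ on $\PP^d$, for $a\in\QQ_{>0}$, have the support property and central charge in $\QQ+i\QQ$. Tensoring by $\cO(1)$ changes their phases $\phi^\pm$ by at most $d/(\pi a)$ \cite[Theorem 2.4 and the proof of Corollary 2.9]{CF}. So we may fix one, $(Z,\cP)$, such that $UF$ lowers $\phi^-$ by at most $\epsilon=1/200$. Put $\delta=2\epsilon$. For $E\in\cD$ we write $Z(E)$ and $\phi^\pm(E)$ for the invariants of $UE$. The values of $Z$ lie in a lattice in $\CC$. By Beilinson's resolution, objects with very large $\phi^-$ lie in very negative degrees for the standard t-structure.

\emph{Step 1: if $\phi^-(E)>\phi^+(E')$, then $\Hom(E,E')=0$.} By adjunction, a map $E\to E'$ factors through the cone of $FUE\to E$. The image of this cone under $U$ is a summand of $UFUE[1]$, so its $\phi^-$ is at least $\phi^-(E)+1-\epsilon$. On iterating, the map factors through objects in arbitrarily negative degrees, and so is zero.

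\emph{Step 2: for every $E$ and $b\in\RR$ there is a triangle $E'\to E\to E''$ with $\phi^-(E')>b-\delta$ and $\phi^+(E'')<b+\delta$.} We call it an \emph{approximate truncation at $b$}. Choose $a\in(b-\epsilon,b)$ with $\tan\pi a$ rational. The heart $\cP(a,a+1]$ is then noetherian \cite[Proposition 5.0.1]{AP}.

Start from $E_0=E$. Let $N_j$ be the part of $UE_j$ with phases $>a+\epsilon$, and let $E_{j+1}$ be the cone of $FN_j\to E_j$. Since $\phi^-(FN_j)>a$, the object $H^0(UE_{j+1})$ of this heart is a quotient of $H^0(UE_j)/H^0(N_j)$. By noetherianity, $H^0(N_j)=0$ for large $j$. For such $j$ write $UFN_j=N_j\oplus N'$, and let $L$ be the cone of $N_j\to UE_j$. The map $N'\to L$ vanishes for phase reasons, so $UE_{j+1}=L\oplus N'[1]$.

From then on $UE_j=L\oplus N_j$, with $L$ fixed and $\phi^-(N_j)\to\infty$. For large $j$, a standard truncation $E_j\to E''$ has $UE''=L$. The fibre of $E\to E''$ has phases $>a$, as required.

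\emph{Step 3: optimal truncations.} Put $h_a=\Im(e^{-i\pi a}Z)$. Call $a$ \emph{generic} if no nonzero value of $Z$ lies on $\RR e^{i\pi a}$. An \emph{$a$-cut} of $E$ is a triangle $E'\to E\to E''$ with $\phi^-(E')>a-\frac34$ and $\phi^+(E'')<a+\frac34$.

For $|b-a|<\frac14$, take cohomology in $\cP(b,b+1]$. Then $H^i(UE')$ vanishes for $i\ge2$ and embeds in $H^i(UE)$ for $i\le0$. Hence $h_b(E')$ is at most the mass of $UE$. Using $b=a\pm\frac18$, we see that a lower bound on $h_a(E')$ confines $Z(E')$ to a bounded, hence finite, set. So some $a$-cut maximizes $h_a(E')$.

Let $\cD_{>a}$ consist of the objects $E$ with $\phi^-(E)>a-\frac34$ for which $h_a(E'')\ge0$ in every $a$-cut. Dually, let $\cD_{<a}$ consist of those with $\phi^+(E)<a+\frac34$ for which $h_a(E')\le0$ in every $a$-cut. By the octahedral axiom, a maximizing cut has $E'\in\cD_{>a}$ and $E''\in\cD_{<a}$. Approximate truncation at $a\mp2\delta$ shows that $\phi^->a-3\delta$ on $\cD_{>a}$ and $\phi^+<a+3\delta$ on $\cD_{<a}$.

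\emph{Step 4: $\Hom(\cD_{>a},\cD_{<b})=0$ for generic $b\le a$.} By Step 1 we may assume $a-b\le6\delta$. Given a morphism $f:E\to G$, take an approximate truncation $K[1]\to\mathrm{cone}(f)\to Q$ at $a+\frac12$. It factors $f$ through an object $I$, with triangles
\[K\to E\to I,\qquad I\to G\to Q.\]
The phases of $I$ lie in $(a-3\delta,b+3\delta)$. So the first triangle is an $a$-cut and the second a $b$-cut, whence $h_a(I)\ge0\ge h_b(I)$. If $I\neq0$, the phase of $Z(I)$ is greater than $a$ and less than $b$, which is impossible. Thus $f=0$.

\emph{Step 5: the slicing.} Steps 3 and 4 give nested t-structures for generic $a$, with truncations $E_{>a}$. Let $a$ vary in a small interval. One approximate truncation is an $a$-cut throughout it, so by Step 3 the charge $Z(E_{>a})$ takes finitely many values. For $b<a$ in this interval, the cone of $E_{>a}\to E_{>b}$ lies in $\cD_{>b}\cap\cD_{<a}$. If it is nonzero, the trivial cuts show that its charge has phase in $(b,a)$.

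It follows that $E_{>a}$ jumps only finitely often, so the categories
\[\cQ(\phi)=\bigcap_{b<\phi<a}\cD_{>b}\cap\cD_{<a}\]
form a slicing compatible with $Z$. Since $U\cQ(\phi)\subset\cP[\phi-3\delta,\phi+3\delta]$, the support property is inherited from $\PP^d$. The class of $UE$ is determined by the numbers $\chi(F\cO(j),E)$, so $Z$ is numerical.
\end{proof}

\section{Winding numbers}\label{sec:winding}

In this section $\Lambda$ is a completed junction model, or the completion of a wire model at the generic point of its singular curve. The latter is a conifold order over a field $K$. A silting object is \emph{reachable} if it is a shift of an iterated mutation of $\Lambda$. The shift is unique, since mutation does not change the degree in which the object sits over the generic point of $\Spec R$.

The four mutations of $T_k$ are $T_{k\pm1}$ and twists of these. Hence every iterated mutation of $\Lambda$ is the image of some $T_k$ under a product of twists. In particular its two summands have consecutive critical slopes.

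\begin{lemma}\label{lem:heart}
Let $\Lambda$ be a junction model, and let $\cH$ be a finite length heart in the category $D^b_{\mathrm{fl}}(\Lambda)$ of complexes with finite length cohomology. There is a reachable silting object $T$ such that $\dim\Hom(T,E[i])$ is the length of $H^i_\cH(E)$ for all $E$ and $i$.
\end{lemma}
\begin{proof}
Let $S$ be the sum of the simple objects of $\cH$. The dg algebra $\RHom(S,S)$ has no negative cohomology, and its $H^0$ is semisimple. By Keller--Nicol\'as \cite{KN}, its dg modules with finite-dimensional cohomology have a silting object, whose summands have simple cohomology.

All its dg modules form the derived category of torsion $\Lambda$-modules, and derived completion identifies this with the category of complete complexes. Since $\Lambda$ has finite global dimension, the modules with finite-dimensional cohomology correspond to perfect complexes. By Calabi--Yau duality on $X$, a shift of the resulting silting object $T$ has $\Hom^*(T,S')=\CC$, in degree zero, for every simple $S'\in\cH$. This gives the length formula.

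The reduction $\bar T$ modulo $s$ is silting on $X_0$. Grothendieck duality makes $\RHom(\bar T,\bar T)$ self-dual over the Gorenstein ring $R_0$. It therefore has no negative cohomology, and $\bar T$ is tilting. By (F3), $\bar T$ is reachable.

Reduction commutes with mutation, because maps between summands of a silting object lift. So $\bar T\cong\bar T'$ for some reachable $T'$. Nakayama's lemma gives $\Hom(T,T'[1])=0$, so this isomorphism lifts and $T\cong T'$.
\end{proof}

To a sequence of mutations attach a finitely supported function $w$ on the critical slopes. A left mutation keeping $V$ contributes $+1$ at $\lambda(V)$, and a right mutation contributes $-1$.

\begin{lemma}\label{lem:winding}
For the conifold order, the function attached to a sequence from $\Lambda$ to a shift of $T$ depends only on $T$. Denoting it by $w_T$, we have
\[w_{\tau_xT}=w_T+2\cdot\mathbf 1_x\]
for every critical slope $x$, where $\mathbf 1_x$ is the indicator function of $x$.
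\end{lemma}
\begin{proof}
Grade the basic conifold algebra so that its four arrows have degree one. Every iterated mutation has a graded lift with the same graded endomorphism algebra. We normalize the lifts by leaving the kept summand unchanged. The exchange triangles show that the two left mutations act on the pair of classes in graded $K$-theory by the Burau matrices
\[A_0=\begin{pmatrix}-q^2&2q\\0&1\end{pmatrix},\qquad A_1=\begin{pmatrix}1&0\\2q&-q^2\end{pmatrix}.\]
A closed sequence returns to the initial lift up to an overall grading shift. It cannot exchange the summands, because both matrices are the identity modulo $2$ at $q=1$. So it gives a relation between $A_0$ and $A_1$ in $\mathrm{PGL}_2$.

Put $-q^2=e^{2\pi i/m}$ and normalize determinants. The traces of $A_0$, $A_1$ and $A_0A_1$ become $2\cos(\pi/m)$, $2\cos(\pi/m)$ and $-2$. These are the standard generators of the $(m,m,\infty)$ triangle group $\ZZ/m*\ZZ/m$. Letting $m$ grow, we conclude that $A_0,A_1$ generate a free group. A closed sequence therefore reduces to the empty one by cancelling inverse mutations, and contributes zero to $w$.

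For the formula, let $x=\lambda(\cV_k)$. Travel from $\Lambda$ to $T_k$, then to $\tau_xT_k$, and then along the image under $\tau_x$ of a path from $T_k$ to $T$. The middle part contributes $2\cdot\mathbf 1_x$, and $\tau_x$ preserves slopes.
\end{proof}

We call the values of $w_T$ the \emph{winding numbers} of $T$.

\begin{lemma}\label{lem:junction}
Let $T$ be a reachable silting object at a junction, and let $w$ be the function attached to a sequence of mutations reaching it. The restriction $T'$ of $T$ to a branch of multiplicity $j$ is reachable, and $w_{T'}(x)=w(x/j)$ for every critical slope $x$ of the branch.
\end{lemma}
\begin{proof}
Note that $x/j$ is always critical at the junction. We argue by induction on the length of the sequence. Consider a mutation of $T$ keeping $V$. The restriction of $V$ has slope $j\lambda(V)$ and is a sum of summands of $T'$, which have consecutive critical slopes.

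If $j\lambda(V)$ is not critical, both summands occur, so the mutation does not change $T'$. If it is critical, only the summand $W$ with that slope occurs. Approximations are preserved by flat base change, so the mutation restricts to the mutation in the same direction keeping $W$.
\end{proof}

\section{Cutting and gluing}\label{sec:cut}

\subsection{Circuits}

\begin{definition}
A \emph{circuit} consists of finite nonempty sets of wires $e$ and junctions $v$, with types $\zeta_e,\zeta_v\in\QQ/\ZZ$ of order divisible by $5$. For each $v$ it includes an injection from the branches of the junction model to the wires. If a branch of multiplicity $j$ is sent to $e$, we say that $v$ lies on $e$ with multiplicity $j$, and require $\zeta_e=j\zeta_v$. The incidence graph must be connected.

The circuit is \emph{unbalanced} if the equations $z_e=jz_v$, one for each incidence, have only the zero solution in $\CC$.
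\end{definition}

\begin{proposition}\label{prop:realize}
For every circuit there are a projective fourfold $Y$, a morphism $\pi:Y\to C$ to a smooth projective curve, sections $\Gamma_e$, points $y_v$ and an order $\Lambda$, with the following properties.
\begin{enumerate}
\item \'Etale locally at $y_v$, the pair $(Y,\Lambda)$ is the junction model of type $\zeta_v$, and its branches are the prescribed sections $\Gamma_e$.
\item At all other points of $\Gamma_e$ it is the wire model of type $\zeta_e$. The orientations along $\Gamma_e$ agree with one another and with those induced at the junctions.
\item Away from $\Gamma=\bigcup\Gamma_e$, the $\Lambda$-modules are the twisted sheaves on a smooth Deligne--Mumford stack.
\item There is a morphism from $Y$ to an abelian variety for which each $y_v$ is isolated in its fibre.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the sections.} Let $A$ be an abelian fourfold. For each $v$ choose a point $a_v\in A$ with formal coordinates. Take the product of an elliptic curve with one copy of $A$ for each wire. By Bertini's theorem, it contains a smooth connected curve $C$ with any prescribed jets at distinct points $c_v$. Write $p_e:C\to A$ for the projections and $\Gamma_e\subset A\times C$ for their graphs.

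Prescribe the jets so that the elliptic curve provides a local coordinate $s$ at $c_v$, and so that $p_e$ agrees to high order with the corresponding branch whenever $v$ lies on $e$. Make the remaining values $p_e(c_v)$ distinct from one another and from $a_v$. By Lagrange interpolation, a change of formal coordinates over $\CC[[s]]$ takes the branches exactly to the $\Gamma_e$.

Let $P$ be the finite set of points of $\Gamma$ over the $c_v$. At $y_v=(a_v,c_v)$ we now have a formal equation $F_{y_v}$ of the junction model, singular along $\Gamma$. At each other $y\in P$, choose an equation $F_y$ of the wire model, singular along $\Gamma$.

\emph{Step 2: a hypersurface.} Work in the semilocal ring of $A\times C$ at $P$. Let $I_e$ be the ideal of $\Gamma_e$, and put $I=\bigcap I_e$, $I^{(2)}=\bigcap I_e^2$ and $K=\CC(C)$. Choose $f\in I^{(2)}$ congruent to each $F_y$ modulo $\fm_y^MI^{(2)}$, with $M$ large.

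Along each branch, the quadratic part of $F_y$ is obtained from $x_1x_2-x_3x_4$ by a matrix in $\mathrm{GL}_4(\CC((s)))$ that respects orientations. For each $e$, approximate these finitely many matrices by one in $\mathrm{GL}_4(K)$. The image of $I^{(2)}$ in $\bigoplus_e(I_e^2/I_e^3)\otimes K$ is a full lattice. So a small correction of $f$ makes its quadratic part along $\Gamma_e$ equal to the resulting oriented split form.

Let $J$ be the relative Jacobian ideal of $F_y$. The ideals $(F_y)+J^2$ and $I^{(2)}$ agree away from $y$. Hence $f-F_y\in\fm_y^{M'}((F_y)+J^2)$, with $M'$ as large as we wish. By Tougeron's implicit function theorem \cite{Tou}, $f$ is a unit times $F_y$ after a coordinate change over $\CC[[s]]$. This change fixes $\Gamma$ and is close to the identity, so it respects orientations.

Let $O$ be the semilocal ring of the hypersurface $f=0$. By Artin approximation it has the required \'etale local form at $P$. By the Morse lemma, its henselization at the generic point $\eta_e$ of $\Gamma_e$ is that of the split conifold over $K$.

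\emph{Step 3: the order.} Choose a common rank $N$ for all the models. We have model orders over the henselizations of $O$ at $P$ and at the $\eta_e$. Since $\zeta_e=j\zeta_v$ and the orientations agree, they become isomorphic over the completion along each formal branch. Fix such isomorphisms. Formal gluing over the one-dimensional rings $O/I^m$ gives compatible finite algebras, hence a finite algebra $\widehat\Lambda$ over the $I$-adic completion $\widehat O$.

By Artin approximation, $\widehat\Lambda$ is isomorphic to the models on \'etale neighbourhoods in $\Spec\widehat O$ of $P$ and of the $\eta_e$, with trivial residue field extensions. The algebra, these neighbourhoods and these isomorphisms are finitely presented data. Approximation for henselian pairs \cite[Tag 0AH5]{St} replaces them by data over an \'etale $O$-algebra $O'$ with $O'/IO'=O/I$, leaving them unchanged modulo $I$.

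Spreading out, we get an affine variety $Y^\circ$ over an open set $C^\circ\subset C$ containing all $c_v$. It contains the sections over $C^\circ$, and carries near them an order satisfying (1) and (2).

\emph{Step 4: completing the sections.} Embed $Y^\circ$ in an affine space over $C^\circ$. Fix $e$ and a point $c\notin C^\circ$ with uniformizer $s$, and let $Q$ denote the conifold. By Step 3 there is a common \'etale neighbourhood
\[Y^\circ_K\longleftarrow W\longrightarrow Q_K\]
of $\eta_e$ and of the vertex, with a $K$-rational base point, on which the two orders agree. Take $W$ affine. On all three varieties use affine coordinates $(x,u)$ centred at the base points, such that the tangent cones are $\{u=0,\ x_1x_2=x_3x_4\}$ and both maps induce the identity on them.

Substitute $(x,u)=s^m(x',u')$ and take closures over $\cO_{C,c}$. For $m\gg0$, the equations reduce modulo $s$ to their lowest order terms, so all three special fibres are $Q$. The two maps extend and are the identity on the special fibres, so by flatness they are \'etale there. Any given closed set missing the base point has closure missing the special fibre, if $m$ is large. The model order on $Q$ is invariant under scaling. By Nisnevich gluing, $\Lambda$ therefore extends across the special fibre as a wire model.

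Do this for all $c\notin C^\circ$. For each $e$, the new coordinates define a projective bundle $\PP_e\to C$ compactifying the ambient affine space. Let $\bar Y$ be the closure of $Y^\circ$ in the fibre product of the $\PP_e$. For $m\gg0$, the rational map from $\PP_e$ to any other $\PP_{e'}$ is regular at $\Gamma_e(c)$, because the constant term of the coordinate change has the largest pole. So near $\Gamma_e(c)$ the variety $\bar Y$ is the model just constructed. We now have (1) and (2) on a neighbourhood of the complete curve $\Gamma$.

\emph{Step 5: extending the order.} Blow up away from $\Gamma$ so that $\bar Y\setminus\Gamma$ is smooth, and so that $\Lambda$ is Azumaya on it outside a simple normal crossing divisor disjoint from $\Gamma$. There $\Lambda=\mathcal{E}nd(\cM)$ for a bundle $\cM$ twisted by a class in $H^2(\mu_N)$. On the $N$th root stack along the components of the divisor, the residues of this class vanish, so it extends by purity.

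Extend $\cM$ as a twisted coherent sheaf. After further blowups over the divisor, the stack is smooth and the extension is locally free. Tensor it with a generating vector bundle on the stack, and push its endomorphism algebra to the projective coarse space $Y$. This gives (3). Near $\Gamma$ it only multiplies the rank $N$.

Finally, $Y$ has rational singularities, so its rational map to $A$ is regular. The map to $A\times C$ is quasi-finite at each $y_v$, and $C$ lies in an abelian variety. This proves (4).
\end{proof}

\subsection{Gluing categories}
Fix a circuit and a realization. Let $U$ be the complement in $Y$ of all the $y_v$, and put $U_v=U\cup\{y_v\}$. The curves $\Gamma_e\cap U$ are disjoint. For $x\in\zeta_e+\ZZ$, the algebras of Lemma \ref{lem:twist} descend to a coherent algebra supported on $\Gamma_e\cap U$. They define an $\cO_U$-linear autoequivalence $\tau_{e,x}$ of $D^b(U,\Lambda)$. Twists along different wires commute.

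For each $v$, let $g_v$ be a product of twists, and their inverses, along the wires through $v$. Let $\cD(g)$ be the homotopy limit whose objects are
\[F\in D^b(U,\Lambda),\qquad F_v\in D^b(U_v,\Lambda),\qquad g_v(F_v|_U)\xrightarrow{\ \sim\ }F.\]
If every $g_v$ is the identity, this is $D^b(Y,\Lambda)$.

\begin{lemma}\label{lem:proper}
The category $\cD(g)$ is smooth and proper. It has the form $\Perf(Y,\cA)$ of Lemma \ref{lem:local}.
\end{lemma}
\begin{proof}
The gluing defines a sheaf of $\cO_Y$-linear categories that locally has a compact generator. By To\"en's theorem \cite{To} it has a global one. Its sheaf of endomorphisms $\cA$ is locally Morita equivalent to $\Lambda$. Morphism complexes are global sections of bounded coherent complexes on $Y$, which gives properness. Smoothness means that the diagonal bimodule is perfect on $Y\times Y$. This can be checked \'etale locally, where it follows from smoothness of the resolutions $X$ and from Proposition \ref{prop:realize}(3).
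\end{proof}

\begin{definition}
The \emph{slope graph} of a circuit has a node $(e,x)$ for each critical slope $x$ of each wire, and a node $(v,\lambda)$ for each critical slope $\lambda$ of each junction. Whenever $v$ lies on $e$ with multiplicity $j$, there is a \emph{link} from each $(e,x)$ to $(v,x/j)$.
\end{definition}

\begin{lemma}\label{lem:moves}
The following moves do not change $\cD(g)$ up to equivalence.
\begin{enumerate}
\item The move at $(v,\lambda)$: replace $g_v$ by $g_v\bigl(\prod\tau_{e,x}\bigr)^{\pm1}$, where the product is over the neighbours of $(v,\lambda)$.
\item The move at $(e,x)$: replace $g_v$ by $\tau_{e,x}^{\pm1}g_v$ for all $v$ on $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:twist}, the product in (1) extends to an autoequivalence over $U_v$, which we apply to $F_v$. For (2), apply $\tau_{e,x}^{\pm1}$ to $F$. This changes every $g_v$. If $v$ is not on $e$, the twist commutes with $g_v$ and extends over $U_v$, so that change can be undone.
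\end{proof}

\subsection{Cutting stability conditions}
Let $\Lambda_v$ and $\Lambda_e$ be the completions of $\Lambda$ at $y_v$ and at $\eta_e$. A reachable silting object $T_v$ over $\Lambda_v$ restricts to a reachable one on each branch, by Lemma \ref{lem:junction}. The order there is obtained from $\Lambda_e$ by extending the ground field from $K$ to $\CC((s))$, and mutation commutes with this extension. So the restriction comes from a unique reachable silting object $T_{v,e}$ over $\Lambda_e$.

\begin{theorem}\label{thm:cut}
Suppose that the circuit is unbalanced and that $\cD(g)$ has a numerical stability condition. Then there are reachable silting objects $T_v$ over $\Lambda_v$ such that, for every wire $e$, the object $g_v(T_{v,e})$ is the same for all $v$ on $e$.
\end{theorem}
\begin{proof}
Let $\cD_v\cong D^b_{\mathrm{fl}}(\Lambda_v)$ be the subcategory of objects supported at $y_v$. By Lemmas \ref{lem:local} and \ref{lem:proper}, the stability condition $(Z,\cP)$ restricts to $\cD_v$.

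Every $E_\eta\in D^b_{\mathrm{fl}}(\Lambda_e)$ is the generic stalk of an object $E\in\cD(g)$ supported on $\Gamma_e$. To see this, extend it as a coherent complex over $U$, and then extend its image under $g_v^{-1}$ over each $U_v$. Such an $E$ defines a functor
\[\Phi_E:D^b(C)\to\cD(g),\qquad G\mapsto E\otimes\pi^*G.\]

We first determine $Z$ on $\cD_v$. Let $\delta_v,\kappa_v$ be the basis of $K_0(\cD_v)_\QQ$ defined by
\[\chi(F,\delta_v)=\rk F,\qquad \chi(F,\kappa_v)=\deg F+\zeta_v\rk F,\]
for $F$ perfect over $\Lambda_v$. The second expression is rank times slope. Define $\delta_e,\kappa_e$ in the same way.

Suppose that $v$ lies on $e$ with multiplicity $j$. The specialization $[E_\eta]\mapsto[\Phi_E(\cO_{c_v})]$ sends $\delta_e$ to $\delta_v$ and $\kappa_e$ to $j\kappa_v$, because twists act trivially on $K$-theory. The numerical class of $\Phi_E(\cO_c)$ does not depend on $c$. Hence $Z(\delta_v)$ and $jZ(\kappa_v)$ are the same for all $v$ on $e$. Since the circuit is connected and unbalanced, all $Z(\delta_v)$ equal one number $z$, and all $Z(\kappa_v)$ vanish. As $\cD_v\ne0$, we have $z\ne0$.

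Rotate so that $z$ is purely imaginary, and put $\cH=\cP(0,1]$ and $r=\Im Z$. On the nonzero objects of $\cH\cap\cD_v$, the function $r$ is positive and takes values in a discrete group. This heart therefore has finite length. Let $T_v$ be the reachable silting object given by Lemma \ref{lem:heart}.

Now apply Lemma \ref{lem:constant} to $\Phi_E$. For $v$ on $e$, let $E_v$ be the completion of $E$ at $y_v$. The groups $M^i=\Hom(T_v,E_v[i])$ are finite $\CC[[s]]$-modules, and $\Phi_E(\cO_{mc_v})$ is the cone of $s^m$ on $E_v$. By Lemma \ref{lem:heart}, the length of its $i$th cohomology in $\cH$ is $m\rk M^i+O(1)$. Length and $r$ are comparable on $\cH\cap\cD_v$. Therefore
\[b^i(c_v)=0\iff\rk M^i=0\iff\Hom\bigl(g_v(T_{v,e}),E_\eta[i]\bigr)=0.\]
The left-hand condition is independent of $v$. So the silting objects $g_v(T_{v,e})$ all define the same t-structure on $D^b_{\mathrm{fl}}(\Lambda_e)$, and hence coincide.
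\end{proof}

\section{Application to the halting problem}\label{sec:machine}

\subsection{The machine}
A \emph{reversible two-counter machine} has a finite set $S$ of states and an injective partial map $f$ on the set $S\times\ZZ_{\ge0}^2$ of configurations. Given the state, and given which counters are zero, either $f$ is undefined, or it passes to a specified state and adds a specified vector among $0,(\pm1,0),(0,\pm1)$.

Morita \cite{Mor} proved that such machines simulate all Turing machines. Applying this to a universal one, we fix a machine $f$ and a computable sequence of configurations $\gamma_n$ such that the run from $\gamma_n$ halts exactly when the $n$th Turing machine does. We may assume that every $\gamma_n$ has a successor.

Encode $(q,a,b)$ by the pair $(q,2^a3^b)$, and add a new state $\infty$. A \emph{rule} is a prescription $(q,m)\mapsto(q',\rho m)$, where $m$ runs over one residue class modulo $360$ prime to $5$, the factor $\rho$ lies in $\{1,2,3,\frac12,\frac13\}$, and $\rho m$ is an integer. We use the following finite list.
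\begin{enumerate}
\item[(a)] The steps of $f$, with the zero tests read from divisibility of $m$ by $2$ and $3$.
\item[(b)] $(q,m)\mapsto(\infty,m)$ for $q\in S$, on each class that contains no code of a configuration in state $q$ having a predecessor.
\item[(c)] $(\infty,m)\mapsto(\infty,2m)$, on every class.
\end{enumerate}
Whether $(q,a,b)$ has a predecessor depends only on $q$, $\min(a,2)$ and $\min(b,2)$. These are determined by $q$ and the class of $m$. So a rule (b) applies to a configuration exactly when it has no predecessor.

\subsection{The circuit}
Take a \emph{state wire} of type $r/5$ for each $q\in S\cup\{\infty\}$ and each $r\in\{1,2,3,4\}$. The pair $(q,m)$ corresponds to the node of slope $m/5$ on the appropriate state wire.

Given a wire of type $\xi$ and $j\in\{2,3\}$, we can connect it to a wire of type $j\xi$ by a junction of type $\xi$. The two wires are attached to branches of multiplicities $1$ and $j$. Every other branch receives a new wire, used nowhere else.

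For a rule on the class $m_0+360\ZZ$, take a new wire of type $\xi=m_0/360$. Connect it to the source state wire by a chain of such junctions whose multiplicities have product $72$. Connect it to the target state wire by a second chain with product $72\rho$. All intermediate wires and junctions are new.

In the slope graph, start at a state node and enter one of these chains. At each junction the slope is divided by $j$. The path continues only if the quotient is critical on the next wire, and all side branches are leaves. The path reaches the wire of type $\xi$ exactly when the starting slope lies in $72(\xi+\ZZ)$ for the source chain, or in $72\rho(\xi+\ZZ)$ for the target chain. It then continues uniquely along the other chain. Since $72(\xi+\ZZ)=(m_0+360\ZZ)/5$, we obtain the following description.

\begin{quote}
$(*)$ Each application of a rule gives a path between the corresponding state nodes. The components that contain state nodes consist of these paths, with finitely many finite trees attached at each node.
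\end{quote}

No code $2^a3^b$ is congruent to $5$ modulo $8$. Hence rules (b) connect every state wire to a wire of the state $\infty$. Rules (c) connect the four wires of that state in a cycle. Thus the circuit is connected. A solution of $z_e=jz_v$ is multiplied by $\rho$ along each rule, and so by $16$ around this cycle. Thus the circuit is unbalanced.

Fix a realization $(Y,\Lambda)$ as in Proposition \ref{prop:realize}. Let $(e_n,x_n)$ be the node of $\gamma_n$. Let $\ell_n$ be the first link on the path from it to the node of $f(\gamma_n)$, and let $v_n$ be the junction of that link. Define
\[\cD_n=\cD(g),\qquad g_{v_n}=\tau_{e_n,x_n},\qquad g_v=\mathrm{id}\ \text{ for }v\ne v_n.\]
This category is glued from the open sets $U_{v_n}$ and $Y\setminus\{y_{v_n}\}$. It is smooth and proper by Lemma \ref{lem:proper}.

The pair $(Y,\Lambda)$ and finitely many \'etale charts covering the wires are defined over a finitely generated field, independently of $n$. On each chart, the map $\Lambda\to\Lambda_{x_n}$ is computed from the Euler sequences on $\PP^1$, as in the proof of Lemma \ref{lem:twist}. Its descent to $U$ can be found by listing all presentations of maps of coherent algebras, together with isomorphisms to these maps on the charts, until a valid one appears. So the gluing data are computable.

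\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[The halting case]
We use Lemma \ref{lem:moves} to remove the twist. Think of a factor $\tau_{e,x}^{\pm1}$ of $g_v$ as a token on the link from $(e,x)$ to $v$. A move at one end of that link removes the token, and places tokens on the other links at that end. This description is valid as long as no $g_v$ contains two tokens on the same wire, since then its factors commute. A token on a finite tree can be pushed to the leaves, where it disappears.

Push the initial token along the path towards $f(\gamma_n)$. After each move, clear the tokens on the attached trees, one at a time, before advancing again. An attached tree stays inside a single chain and its side wires, so the condition on tokens is maintained.

Every later configuration in the run has a predecessor, so no rule (b) applies to it. By injectivity, its only incoming rule is the one just traversed. By $(*)$, the token therefore follows the run without leaving other tokens behind. At the halting configuration only finite trees remain, and all tokens disappear. Hence $\cD_n\cong D^b(Y,\Lambda)$, and Proposition \ref{prop:exist} applies.
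\end{proof}

\begin{proof}[The nonhalting case]
Suppose that $\cD_n$ has a numerical stability condition, and take the objects $T_v$ of Theorem \ref{thm:cut}. Define a function $w$ on the nodes of the slope graph. On the nodes of a junction $v$, use any sequence of mutations reaching $T_v$. On the nodes of a wire $e$, use the winding numbers of the common object $g_v(T_{v,e})$. The circuit is finite, so $w$ has finite support. By Lemmas \ref{lem:winding} and \ref{lem:junction}, it takes equal values at the two ends of every link except $\ell_n$, where the values differ by $2$.

If the run from $\gamma_n$ repeats a configuration, then by injectivity it is periodic. In that case $\ell_n$ lies on a cycle, around which $w$ changes exactly once. This is impossible.

Otherwise the run is infinite, so the forward end of $\ell_n$ is joined to infinitely many nodes without crossing $\ell_n$. The same holds for the backward end. Indeed, either $\gamma_n$ has an infinite sequence of predecessors, or its history begins at a configuration without a predecessor. In the second case, a rule (b) leads from there to the state $\infty$, where rules (c) give an infinite path. Since $w$ has finite support, it vanishes at both ends of $\ell_n$, a contradiction.
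\end{proof}

\section{Conclusions}

Any two of the categories $\cD_n$ are equivalent Zariski locally on $Y$, and their local t-structures at the junctions are described by mutation. Nevertheless the problem of gluing these local data contains the halting problem. Consequently no list of obstructions can be both complete and effectively checkable: the set of $n$ for which $\cD_n$ has no numerical stability condition is not recursively enumerable.

\subsection{Future directions}
The proof of nonexistence uses that the central charge is numerical, and says nothing about other central charges. We have also not realized the $\cD_n$ as Fukaya categories. It would be interesting to know whether the same phenomenon occurs for fully stopped Weinstein manifolds, and if so, in which dimension the effective picture of \cite{HKK,Tak} first fails.

\end{document}
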